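\documentclass[twoside]{article}

\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,latexsym}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ip}[2]{{\langle {#1} , {#2} \rangle}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\large
\title{Amenability of the algebra of all operators on a universal Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the algebra $\mc B(C_p)$ of all operators on W.\,B.~Johnson's space
$C_p$ is amenable for $1<p<\infty$.  When $p\neq2$, the same is true for a suitable
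infinite-dimensional subspace of $\ell^p$.  Indeed, every ultrapower of these algebras
is amenable, with constant $1$.  Thus $\mc B(E)$ can be amenable for a separable,
uniformly convex space $E$ which is isomorphic to its square.  We also show that every
Banach space is $1$-complemented in some $E$ for which $\mc B(E)$ is amenable, and that
every separable unital Banach algebra is a corner of a separable amenable one.
Along the way, we characterise the Banach algebras all of whose ultrapowers are amenable.
\end{abstract}

\section{Introduction}

For a Banach space $E$, let $\mc B(E)$ be the Banach algebra of all bounded operators on
$E$.  In the memoir which introduced amenable Banach algebras, B.\,E.~Johnson asked whether
$\mc B(E)$ can be amenable when $E$ is infinite-dimensional, \cite[10.4]{BEJ}.  For Hilbert
space, the theory of nuclear C$^*$-algebras shows that it is not (see \cite{Was}).  Read
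dealt with $\ell^1$ in \cite{Read}, and his argument was simplified and extended by Pisier
and Ozawa in \cite{Pisier} and \cite{Ozawa}.  Building on \cite{DR} and \cite{Ozawa}, Runde
proved in \cite{RundeLp} that $\mc B(\ell^p)$ is never amenable.  In the other direction,
Argyros and Haydon constructed in \cite{AH} a predual of $\ell^1$ on which every operator is
a scalar plus a compact operator, and Dales observed that $\mc B(E)$ is then amenable.
All of this suggests that $\mc B(E)$ can be amenable only when $E$ has very few operators.

In \cite{Daws}, Daws calls a Banach algebra \emph{ultra-amenable} when all of its
ultrapowers are amenable.  He shows that this is very restrictive: it forces a C$^*$-algebra
to be subhomogeneous, and it holds for $\ell^1(G)$ only when $G$ is finite.  One of his
reasons for introducing the notion was that it might be easier to decide for $\mc B(E)$
than amenability is.

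We shall show that $\mc B(E)$ can be amenable, and even ultra-amenable, for spaces with
a great many operators.  Recall from \cite{WBJ1} that $C_p$ is the $\ell^p$-sum of a
sequence of spaces which is dense, for the Banach--Mazur distance, in the class of all
finite-dimensional spaces.  Our main result (Theorem~\ref{main} and
Corollary~\ref{examples}) is that \emph{$\mc B(C_p)$ is ultra-amenable for $1<p<\infty$,
and that if also $p\neq2$, then $\ell^p$ has an infinite-dimensional closed subspace $E$
with $\mc B(E)$ ultra-amenable}.  This answers Runde's question of whether $\mc B(E)$
can be amenable for an infinite-dimensional reflexive space, \cite[Question~2]{RundeSurvey}.
It also shows that the algebra $\mc K(C_p)$ of compact operators is amenable.  That problem
was raised by Gr{\o}nb{\ae}k, Johnson and Willis in \cite[Section~7]{GJW}, and was taken
up by Blanco and Gr{\o}nb{\ae}k in \cite[Section~3]{BG}.  Our result contradicts a claim
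in the preprint \cite{DN}.  After Corollary~\ref{examples}, we give a counter-example to the
principle on which that claim is based.

The method applies in complete generality.  We prove that \emph{every Banach space $X$ is
$1$-complemented in a space $E$ with $\mc B(E)$ ultra-amenable}, where $E$ is reflexive, or
super-reflexive, if $X$ is (Theorem~\ref{every_space}).  We prove that \emph{every unital
Banach algebra $\mc A$ is a corner of an ultra-amenable Banach algebra}, which is separable
if $\mc A$ is (Theorem~\ref{every_algebra}).  We also find a separable reflexive space $E$
without the approximation property for which $\mc K(E)$ is amenable.  Finally, we settle two
problems left open in \cite{Daws} and its erratum: ultra-amenability of $\mc A$ is equivalent
to amenability of all the algebras $\ell^\infty(\mc A,I)$, but it does not imply amenability
of $\mc A''$.

Everything rests on one elementary construction.  Given contractions $T_1,\ldots,T_n$ on a
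Banach space $X$, we renorm a finite power $Y$ of $X$ so that the obvious decomposition of
$\id_X$ through $Y$, viewed as a member of $\mc B(Y,X)\otimes\mc B(X,Y)$, almost commutes with
each $T_i$.  The power needed does not depend upon $X$ or the $T_i$.  So we can carry out the
construction on all the blocks of a block-diagonal operator at once, and a sufficiently
universal space absorbs the result.

Passing diagonals between spaces by factorisation goes back to \cite{GJW}, and exact diagonals
in $\mc B(Y,X)\otimes\mc B(X,Y)$, for finite-dimensional $X$ and $Y$, are the generalised
diagonals of \cite{BG}.  We make a tensor small by expanding its different pieces in
different bases.  This idea comes from the constructions of spaces without the approximation
property by Enflo and, especially, Szankowski (see \cite{Enflo} and \cite{Sz}).

\subsection{Notation and basic concepts}

Scalars are complex.  The dual of a Banach space $E$ is $E'$, and $p'$ is the index conjugate
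to $p\in[1,\infty]$.  We write $(\bigoplus_\gamma X_\gamma)_p$ for the $\ell^p$-sum of a
family of Banach spaces, with the convention that \emph{for $p=\infty$ this is the
$c_0$-sum}.  The $\ell^q$-sum of $L$ copies of $X$ is $\ell^q_L(X)$.  For a Banach algebra
$\mc A$ and a set $I$, we let $\ell^\infty(\mc A,I)$ be the algebra of all bounded functions
$I\rightarrow\mc A$.  For an ultrafilter $\mc U$ on $I$, the ultrapower $(\mc A)_{\mc U}$ is
the quotient of this algebra by the functions which tend to zero along $\mc U$.

All tensor products are algebraic.  For $\tau\in E\otimes F$ and $N\geq1$, set
\[ \|\tau\|_{(N)} = \inf\Big\{ \sum_{k=1}^N \|x_k\|\|y_k\| :
\tau=\sum_{k=1}^N x_k\otimes y_k \Big\}, \]
where $\inf\emptyset=\infty$.  Then $\|\sigma+\tau\|_{(M+N)}\leq\|\sigma\|_{(M)}+
\|\tau\|_{(N)}$, and the projective norm is $\|\tau\|_\pi=\inf_N\|\tau\|_{(N)}$.

On $\mc A\otimes\mc A$ we have the operations
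\[ a\cdot(x\otimes y)=ax\otimes y, \qquad (x\otimes y)\cdot a=x\otimes ya, \qquad
\Delta(x\otimes y)=xy. \]
The same formulae make $\mc B(Y,X)\otimes\mc B(X,Y)$ into a $\mc B(X)$-bimodule, and define a
map $\Delta$ from it to $\mc B(X)$.  The algebra $\mc A$ is \emph{$C$-amenable} when, given
$a_1,\ldots,a_n\in\mc A$ and $\epsilon>0$, we can find $\tau\in\mc A\otimes\mc A$ with
\[ \|\tau\|_\pi<C+\epsilon, \quad \|a_i\cdot\tau-\tau\cdot a_i\|_\pi<\epsilon, \quad
\|\Delta(\tau)a_i-a_i\|<\epsilon \qquad (1\leq i\leq n). \]
It is \emph{amenable} when it is $C$-amenable for some $C$.  An amenable algebra has a bounded
approximate identity, and amenability passes to quotients, opposite algebras and finite direct
sums; see \cite[Chapter~2]{RundeBook}.  Ultra-amenability passes to quotients, and to closed
ideals which have a bounded approximate identity, by \cite[Proposition~5.2]{Daws}.

\section{Diagonals of bounded length}

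We start with a criterion for ultra-amenability.  It should be compared with
\cite[Theorem~5.6]{Daws}, which by the erratum to that paper is valid when the ultrapowers of
$\mc A$ have the bounded approximation property.  We avoid any such hypothesis by bounding
the length of the commutators, as well as the length of the diagonal.

\begin{definition}
A Banach algebra $\mc A$ is \emph{uniformly $C$-amenable} if, for each $n\geq1$ and
$\epsilon>0$, there is $N$ such that, for all $a_1,\ldots,a_n$ in the closed unit ball of
$\mc A$, some $\tau\in\mc A\otimes\mc A$ satisfies
\begin{equation}\label{eq:unif}
\|\tau\|_{(N)}\leq C+\epsilon, \quad \|a_i\cdot\tau-\tau\cdot a_i\|_{(N)}\leq\epsilon, \quad
\|\Delta(\tau)a_i-a_i\|\leq\epsilon \qquad (1\leq i\leq n).
\end{equation}
\end{definition}

Such an algebra is obviously $C$-amenable.  As $\|b\cdot\tau-\tau\cdot b\|_{(2N)}\leq
2\|b\|\|\tau\|_{(N)}$ for any $b\in\mc A$, it is enough to check the definition on a dense set
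of $n$-tuples from the unit ball.

Let $\mf A=\ell^\infty(\mc A,I)$ and let $u=\sum_k x_k\otimes y_k\in\mf A\otimes\mf A$.  For
$t\in I$, for $P\subseteq I$, and for a finite partition $\mc P$ of $I$, we set
\[ u(t)=\sum_k x_k(t)\otimes y_k(t), \qquad u_P=\sum_k \chi_Px_k\otimes\chi_Py_k, \qquad
u_{\mc P}=\sum_{P\in\mc P}u_P. \]
The map $u\mapsto u_{\mc P}$ is an $\mf A$-bimodule homomorphism, and
$\Delta(u_{\mc P})=\Delta(u)$.

\begin{lemma}\label{partition}
Suppose that $\sup_t\|u(t)\|_{(N)}<c$.  Then there is a finite partition $\mc P_0$ of $I$
such that $\|u_{\mc P}\|_\pi\leq c$ for every finite partition $\mc P$ refining $\mc P_0$.
\end{lemma}
\begin{proof}
Suppose first that $\mc P$ is a finite partition with $\|u_P\|_\pi<c$ for each $P\in\mc P$.
Then $u_P=c\,\mathbb E(\xi_P\otimes\eta_P)$, where $(\xi_P,\eta_P)$ is a finitely-valued
random pair of members of the unit ball of $\mf A$, both supported on $P$.  Let $(\omega_P)$
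be independent random signs, independent also of these pairs.  Then
\[ u_{\mc P}=c\,\mathbb E\Big( \sum_P\omega_P\xi_P \otimes \sum_P\omega_P\eta_P \Big), \]
and so $\|u_{\mc P}\|_\pi\leq c$.  Shrinking $P$ does not increase $\|u_P\|_\pi$.  It hence
suffices to cover $I$ by finitely many sets $P$ with $\|u_P\|_\pi<c$.

For some $\delta>0$, we can write $u(t)=\sum_{k=1}^N z_k(t)\otimes w_k(t)$ for each $t$, with
$\|z_k(t)\|=\|w_k(t)\|$ and $\sum_k\|z_k(t)\|^2<c-2\delta$.  Let
$u'=\sum_k z_k\otimes w_k\in\mf A\otimes\mf A$.  If each function $t\mapsto\|z_k(t)\|^2$
varies by at most $\delta/N$ on $P$, then $\|u'_P\|_\pi<c-\delta$.

Now let $u''=u-u'=\sum_{k=1}^L x_k\otimes y_k$, and let $K$ bound the norms of all the $x_k$
and $y_k$.  Let $Q(t)$ be the matrix of the orthogonal projection of $\mathbb C^L$ onto
$\{\xi:\sum_k\xi_kx_k(t)=0\}$.  As $u''(t)=0$, this subspace contains
$(\ip{\mu}{y_k(t)})_k$ for each $\mu\in\mc A'$.  Thus
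\[ \sum_k Q_{kl}(t)x_k(t)=0, \qquad \sum_l Q_{kl}(t)y_l(t)=y_k(t). \]
For any scalar matrix $Q$, we have that
\[ u''=\sum_l\Big(\sum_kQ_{kl}x_k\Big)\otimes y_l
+\sum_kx_k\otimes\Big(y_k-\sum_lQ_{kl}y_l\Big). \]
If every entry of $Q(t)$ varies by at most $\eta$ on $P$, then taking $Q=Q(t_0)$ for some
$t_0\in P$ gives $\|u''_P\|_\pi\leq2L^2K^2\eta$.  This is at most $\delta$ for small $\eta$.
We have asked only that finitely many bounded scalar functions be nearly constant on $P$,
so finitely many such sets cover $I$.
\end{proof}

\begin{theorem}\label{ua_char}
For a Banach algebra $\mc A$ and $C\geq1$, the following are equivalent:
\begin{enumerate}
\item\label{ua:one} $\mc A$ is uniformly $C$-amenable;
\item\label{ua:two} $\ell^\infty(\mc A,I)$ is $C$-amenable for every set $I$;
\item\label{ua:three} every ultrapower of $\mc A$ is $C$-amenable;
\item\label{ua:four} $(\mc A)_{\mc U}$ is $C$-amenable for some non-principal ultrafilter
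$\mc U$ on $\mathbb N$.
\end{enumerate}
In particular, $\mc A$ is ultra-amenable if and only if it is uniformly $C$-amenable for
some $C$.
\end{theorem}
\begin{proof}
Assume (\ref{ua:one}).  Let $a_1,\ldots,a_n$ be in the unit ball of
$\mf A=\ell^\infty(\mc A,I)$, and let $\epsilon>0$.  For each $t\in I$, choose $\tau_t$
satisfying (\ref{eq:unif}) for $a_1(t),\ldots,a_n(t)$.  Write
$\tau_t=\sum_{k=1}^Nx_k(t)\otimes y_k(t)$ with all the vectors of norm at most
$(C+2\epsilon)^{1/2}$, and let $\tau=\sum_kx_k\otimes y_k\in\mf A\otimes\mf A$.  Apply
Lemma~\ref{partition} to $\tau$ and to each $a_i\cdot\tau-\tau\cdot a_i$, and let $\mc P$ be a
common refinement of the partitions obtained.  Then
\[ \|\tau_{\mc P}\|_\pi\leq C+2\epsilon, \quad
\|a_i\cdot\tau_{\mc P}-\tau_{\mc P}\cdot a_i\|_\pi\leq2\epsilon, \quad
\|\Delta(\tau_{\mc P})a_i-a_i\|\leq\epsilon, \]
which gives (\ref{ua:two}).  Taking quotients, (\ref{ua:two}) implies (\ref{ua:three}), and
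trivially (\ref{ua:three}) implies (\ref{ua:four}).

Suppose that (\ref{ua:four}) holds, but that (\ref{ua:one}) fails for some $n$ and
$\epsilon$.  For each $N\in\mathbb N$, choose $a_1^{(N)},\ldots,a_n^{(N)}$ in the unit ball of
$\mc A$ for which (\ref{eq:unif}) has no solution.  Let $a_i\in(\mc A)_{\mc U}$ be the class of
$(a_i^{(N)})_N$.  For some $L$, we can find tensors over $(\mc A)_{\mc U}$,
\[ \tau=\sum_{k=1}^Lx_k\otimes y_k, \qquad
a_i\cdot\tau-\tau\cdot a_i=\sum_{k=1}^Lz_{ik}\otimes w_{ik}, \]
with $\sum_k\|x_k\|\|y_k\|<C+\epsilon$, with $\sum_k\|z_{ik}\|\|w_{ik}\|<\epsilon$, and with
$\|\Delta(\tau)a_i-a_i\|<\epsilon$.  Let $x\mapsto(\theta_Nx)_N$ be a linear, not necessarily
bounded, right inverse to the quotient map
$\ell^\infty(\mc A,\mathbb N)\rightarrow(\mc A)_{\mc U}$.  Set
$\tau_N=(\theta_N\otimes\theta_N)(\tau)$.  By linearity,
\begin{align*}
a_i^{(N)}\cdot\tau_N-\tau_N\cdot a_i^{(N)} ={}& \sum_k\theta_Nz_{ik}\otimes\theta_Nw_{ik}
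+\sum_k\big(a_i^{(N)}\theta_Nx_k-\theta_N(a_ix_k)\big)\otimes\theta_Ny_k \\
&-\sum_k\theta_Nx_k\otimes\big((\theta_Ny_k)a_i^{(N)}-\theta_N(y_ka_i)\big).
\end{align*}
Along $\mc U$, the differences in brackets tend to zero, and
$\|\theta_Nx\|\rightarrow\|x\|$ for each $x$.  Also, $(\Delta(\tau_N))_N$ represents
$\Delta(\tau)$.  So, for some $N\geq3L$, the tensor $\tau_N$ satisfies (\ref{eq:unif}) for
$a_1^{(N)},\ldots,a_n^{(N)}$, which is a contradiction.
\end{proof}

\section{A renorming construction}\label{renorm_sec}

The only geometric fact which we need is that, for $q\neq2$, one vector space can carry many
$\ell^q$-norms, each having an Auerbach basis which is very short in all of the others.

\begin{lemma}\label{norms}
Let $1\leq q\leq\infty$ with $q\neq2$, let $\Omega$ be a finite set, and let $\delta>0$.
There is $M\geq1$ such that, for each $\alpha\in\Omega$, we can find an invertible $M\times M$
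matrix $U_\alpha$ and a basis $(v_{\alpha,k})_{k=1}^M$ of $\mathbb C^M$, with dual basis
$(f_{\alpha,k})_{k=1}^M$, satisfying
\[ \|U_\alpha v_{\alpha,k}\|_q=1, \qquad
|\ip{f_{\alpha,k}}{v}|\leq\|U_\alpha v\|_q \quad (v\in\mathbb C^M), \qquad
\|U_\beta v_{\alpha,k}\|_q\leq\delta \quad (\beta\neq\alpha). \]
\end{lemma}
\begin{proof}
Let $m$ be a power of $2$ with $m^{-|1-2/q|}\leq\delta$, and set $\theta=m^{1/q-1/2}$.  Let $H$
be the $m\times m$ matrix which is a tensor power of
$2^{-1/2}\big(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\big)$.  Thus $H$ is symmetric,
$H^2$ is the identity, and every entry of $H$ is $\pm m^{-1/2}$.

Let $M=m^{|\Omega|}$, and regard $\mathbb C^M$ as a tensor product of copies of $\mathbb C^m$
indexed by $\Omega$.  For $D\subseteq\Omega$, let $H_D$ act as $H$ on the factors in $D$, and as
the identity on the rest.  Then $H_DH_{D'}=H_{D\triangle D'}$.  Each row and each column of
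$H_D$ has $m^{|D|}$ non-zero entries, all of modulus $m^{-|D|/2}$, and so has $q$-norm
$\theta^{|D|}$ and $q'$-norm $\theta^{-|D|}$.

If $q>2$, let $D_\alpha=\{\alpha\}$ and $d=0$.  If $q<2$, let
$D_\alpha=\Omega\setminus\{\alpha\}$ and $d=|\Omega|$.  In both cases,
$|D_\alpha\triangle\{\alpha\}|=d$.  With $(e_k)$ the standard basis of $\mathbb C^M$, set
\[ U_\alpha=H_{\{\alpha\}}, \qquad v_{\alpha,k}=\theta^{-d}H_{D_\alpha}e_k. \]
The dual basis is given by
\[ \ip{f_{\alpha,k}}{v}=\theta^d(H_{D_\alpha}v)_k
=\theta^d\big(H_{D_\alpha\triangle\{\alpha\}}U_\alpha v\big)_k, \]
and so $|\ip{f_{\alpha,k}}{v}|\leq\|U_\alpha v\|_q$ by H\"older's inequality.  Finally,
$\|U_\beta v_{\alpha,k}\|_q=\theta^{|D_\alpha\triangle\{\beta\}|-d}$.  This is $1$ when
$\beta=\alpha$.  When $\beta\neq\alpha$, it is $\theta^2$ if $q>2$ and $\theta^{-2}$ if $q<2$,
and so it equals $m^{-|1-2/q|}$ in either case.
\end{proof}

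\subsection{Finitely many operators}

Fix $q\in[1,\infty]$ with $q\neq2$, fix $n\geq1$, and fix $0<\epsilon<1$.  Let $\Omega$ be the
disjoint union of the sets
\[ \Omega_0=\{1,2\}, \qquad \Omega_i=\{i\}\times\{1,2\}\times\{1,-1\} \quad (1\leq i\leq n). \]
Apply Lemma~\ref{norms} with $\delta=\epsilon/(2|\Omega|)$, and set $N=4M$ and $L=|\Omega|M$.
These choices are made once and for all, and depend only upon $q$, $n$ and $\epsilon$.

Now let $X$ be any Banach space, and let $T=(T_1,\ldots,T_n)$ be a tuple of contractions on
$X$.  For $j=1,2$, let $\pi_j:X^2\rightarrow X$ and $\iota_j:X\rightarrow X^2$ be the coordinate
maps.  We define rows $r_\alpha:X^2\rightarrow X$ and columns $c_\alpha:X\rightarrow X^2$ by
\begin{align*}
r_\alpha&=\pi_j, & c_\alpha&=\iota_j && (\alpha=j\in\Omega_0), \\
r_\alpha&=T_i\pi_j+\omega\pi_{3-j}, & c_\alpha&=\iota_j-\omega\iota_{3-j}T_i
&& (\alpha=(i,j,\omega)\in\Omega_i).
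\end{align*}
Multiplying out, we see that
\begin{equation}\label{eq:products}
r_\alpha c_\alpha=\id_X \quad (\alpha\in\Omega_0), \qquad
r_\alpha c_\alpha=0 \quad (\alpha\notin\Omega_0), \qquad
\|r_\beta c_\alpha\|\leq2 \quad (\alpha,\beta\in\Omega).
\end{equation}
Let $\sigma=\pi_1\otimes\iota_1+\pi_2\otimes\iota_2$.  The cross terms cancel on summing over
$\omega$, and so
\begin{equation}\label{eq:sigma}
\sum_{\alpha\in\Omega_i}r_\alpha\otimes c_\alpha
=2\sum_{j=1}^2\big(T_i\pi_j\otimes\iota_j-\pi_{3-j}\otimes\iota_{3-j}T_i\big)
=2(T_i\cdot\sigma-\sigma\cdot T_i) \qquad (1\leq i\leq n).
\end{equation}
Thus each commutator is a sum of elementary tensors whose two factors multiply to zero.

Let $Y=Y(X,T)$ be the vector space $\mathbb C^M\otimes X^2=X^{2M}$.  Identify
$\mathbb C^M\otimes X$ with $\ell^q_M(X)$, and define
\[ \|y\|_Y=\big\|\big((U_\beta\otimes r_\beta)y\big)_{\beta\in\Omega}\big\|_{\ell^q_L(X)}
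\qquad (y\in Y). \]
As the $U_\beta$ are invertible, we recover $y$ from the two terms with $\beta\in\Omega_0$ by
applying fixed scalar matrices.  Hence $\|y\|_Y$ is equivalent to the maximum of the norms of
the $2M$ coordinates of $y$, with constants depending only upon $q$, $n$ and $\epsilon$.  So $Y$
is isomorphic to $X^{2M}$, and is isometric to a closed subspace of $\ell^q_L(X)$.

For $\alpha\in\Omega$ and $1\leq k\leq M$, define $R_{\alpha,k}\in\mc B(Y,X)$ and
$S_{\alpha,k}\in\mc B(X,Y)$ by
\[ R_{\alpha,k}=f_{\alpha,k}\otimes r_\alpha, \qquad
S_{\alpha,k}(x)=v_{\alpha,k}\otimes c_\alpha(x) \quad (x\in X), \]
and let
\begin{equation}\label{eq:tau}
\tau=\frac{1}{2M}\sum_{\alpha\in\Omega_0}\sum_{k=1}^MR_{\alpha,k}\otimes S_{\alpha,k}
\in\mc B(Y,X)\otimes\mc B(X,Y).
\end{equation}

\begin{proposition}\label{key}
The operators just defined have the following properties:
\begin{enumerate}
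\item\label{key:one} $\|R_{\alpha,k}\|\leq1$ for all $\alpha$ and $k$;
\item\label{key:two} if $\alpha\in\Omega_0$, then $R_{\alpha,k}S_{\alpha,k}=\id_X$ and
$\|S_{\alpha,k}\|\leq1+\epsilon$, and even $\|S_{\alpha,k}\|\leq1$ when $q=\infty$;
\item\label{key:three} if $\alpha\notin\Omega_0$, then $\|S_{\alpha,k}\|\leq\epsilon$;
\item\label{key:four} $T_i\cdot\tau-\tau\cdot T_i=\frac{1}{4M}\sum_{\alpha\in\Omega_i}
\sum_{k=1}^MR_{\alpha,k}\otimes S_{\alpha,k}$ for $1\leq i\leq n$.
\end{enumerate}
Consequently,
\begin{equation}\label{eq:key}
\Delta(\tau)=\id_X, \qquad \|\tau\|_{(N)}\leq1+\epsilon, \qquad
\|T_i\cdot\tau-\tau\cdot T_i\|_{(N)}\leq\epsilon \quad (1\leq i\leq n).
\end{equation}
\end{proposition}
\begin{proof}
By Lemma~\ref{norms}, $f_{\alpha,k}=gU_\alpha$ for some functional $g$ with $\|g\|_{q'}\leq1$.
Thus $R_{\alpha,k}=(g\otimes\id_X)(U_\alpha\otimes r_\alpha)$.  Here
$U_\alpha\otimes r_\alpha:Y\rightarrow\ell^q_M(X)$ is a contraction by the definition of the
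norm, and $g\otimes\id_X:\ell^q_M(X)\rightarrow X$ is a contraction by H\"older's inequality.
This shows (\ref{key:one}).

For $x\in X$, we have that $(U_\beta\otimes r_\beta)S_{\alpha,k}(x)
=U_\beta v_{\alpha,k}\otimes r_\beta c_\alpha(x)$.  So $\|S_{\alpha,k}(x)\|_Y$ is the $q$-norm
of the family of numbers
\[ \|U_\beta v_{\alpha,k}\|_q\,\|r_\beta c_\alpha(x)\| \qquad (\beta\in\Omega). \]
By (\ref{eq:products}), the term with $\beta=\alpha$ is $\|x\|$ if $\alpha\in\Omega_0$, and is
zero otherwise.  Every other term is at most $2\delta\|x\|=\epsilon\|x\|/|\Omega|$.  As also
$R_{\alpha,k}S_{\alpha,k}=r_\alpha c_\alpha$, we obtain (\ref{key:two}) and (\ref{key:three}).

Let $(v_k)$ be any basis of $\mathbb C^M$, with dual basis $(f_k)$.  Define
\[ \Theta:\mc B(X^2,X)\otimes\mc B(X,X^2)\rightarrow\mc B(Y,X)\otimes\mc B(X,Y); \quad
r\otimes c\mapsto\sum_{k=1}^M(f_k\otimes r)\otimes(v_k\otimes c), \]
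where $v_k\otimes c$ is the map $x\mapsto v_k\otimes c(x)$.  This is a $\mc B(X)$-bimodule
homomorphism.  The tensor $\sum_kf_k\otimes v_k$ does not depend upon the basis, and so neither
does $\Theta$.  We may hence use a different basis for each $\alpha$, which gives
\[ \Theta(r_\alpha\otimes c_\alpha)=\sum_{k=1}^MR_{\alpha,k}\otimes S_{\alpha,k}
\qquad (\alpha\in\Omega). \]
In particular $\Theta(\sigma)=2M\tau$, and applying $\Theta$ to (\ref{eq:sigma}) yields
(\ref{key:four}).  Now (\ref{eq:key}) is immediate.
\end{proof}

\subsection{Direct sums}

We keep $q$, $n$ and $\epsilon$ fixed.  As none of the scalar data depends upon $X$ or $T$, we
can treat a whole family of spaces simultaneously.

\begin{proposition}\label{sums}
Let $1\leq p\leq\infty$, let $(X_\gamma)$ be a family of Banach spaces, and let
$D^\gamma=(D^\gamma_1,\ldots,D^\gamma_n)$ be a tuple of contractions on $X_\gamma$.  Set
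\[ X=\Big(\bigoplus_\gamma X_\gamma\Big)_p, \qquad
Y=\Big(\bigoplus_\gamma Y(X_\gamma,D^\gamma)\Big)_p, \qquad
D_i=\bigoplus_\gamma D_i^\gamma\in\mc B(X). \]
Then there is $\tau\in\mc B(Y,X)\otimes\mc B(X,Y)$ satisfying (\ref{eq:key}), with $D_i$ in
place of $T_i$.
\end{proposition}
\begin{proof}
The isomorphisms between $Y(X_\gamma,D^\gamma)$ and $X_\gamma^{2M}$ are uniform in $\gamma$.
So $Y$ is the vector space $X^{2M}$, with a norm equivalent to that of $Y(X,D)$, where
$D=(D_1,\ldots,D_n)$.  Form $R_{\alpha,k}$, $S_{\alpha,k}$ and $\tau$ for $X$ and $D$.  The
algebraic identities in Proposition~\ref{key} are not affected by the change of norm.  Moreover,
$R_{\alpha,k}$ and $S_{\alpha,k}$ are the direct sums of the corresponding operators for
$X_\gamma$ and $D^\gamma$.  The norm of such a direct sum is the supremum of the norms of the
summands, so the estimates in Proposition~\ref{key} hold for the norm of $Y$ as well.
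\end{proof}

\section{Algebras of operators}

To obtain a diagonal for $\mc B(E)$, we need to replace given operators on $E$ by
block-diagonal ones, and then to find room in $E$ for the space $Y$.

\begin{proposition}\label{transfer}
Let $E$ be a Banach space, and let $p,q\in[1,\infty]$ with $q\neq2$.  Suppose that, for all
$n\geq1$, all $0<\epsilon<1$, and all contractions $T_1,\ldots,T_n$ on $E$, we can find
$X$, $Y$ and $D_1,\ldots,D_n$ as in Proposition~\ref{sums} such that:
\begin{enumerate}
\item\label{tr:one} there are $V:E\rightarrow X$ and $W:X\rightarrow E$ with $WV=\id_E$,
$\|V\|\leq1$, $\|W\|\leq1+\epsilon$, and
\[ \|VT_i-D_iV\|\leq\epsilon, \quad \|T_iW-WD_i\|\leq\epsilon \qquad (1\leq i\leq n); \]
\item\label{tr:two} there are $A:Y\rightarrow E$ and $B:E\rightarrow Y$ with $BA=\id_Y$ and
$\|A\|\|B\|\leq1+\epsilon$.
\end{enumerate}
Then $\mc B(E)$ is uniformly $1$-amenable.
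\end{proposition}
\begin{proof}
Let $\tau$ be given by Proposition~\ref{sums}, and define
\begin{equation}\label{eq:push}
\Xi:\mc B(Y,X)\otimes\mc B(X,Y)\rightarrow\mc B(E)\otimes\mc B(E); \quad
R\otimes S\mapsto WRB\otimes ASV.
\end{equation}
Then $\Delta(\Xi(\tau))=W\Delta(\tau)V=\id_E$ and $\|\Xi(\tau)\|_{(N)}\leq(1+\epsilon)^3$.  For
any representation $\tau=\sum_{l=1}^NR_l\otimes S_l$,
\begin{align*}
T_i\cdot\Xi(\tau)-\Xi(\tau)\cdot T_i={}&\Xi(D_i\cdot\tau-\tau\cdot D_i)
+\sum_l(T_iW-WD_i)R_lB\otimes AS_lV \\
&+\sum_lWR_lB\otimes AS_l(D_iV-VT_i).
\end{align*}
Hence $\|T_i\cdot\Xi(\tau)-\Xi(\tau)\cdot T_i\|_{(3N)}\leq3\epsilon(1+\epsilon)^3$.  As $N$ does
not depend upon the $T_i$, the result follows.
\end{proof}

\subsection{Sums of finite-dimensional spaces}

The following lemma is an $\ell^p$ version of a familiar device from the theory of extensions
of C$^*$-algebras; compare the use of quasicentral approximate identities in \cite{Arveson}.

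\begin{lemma}\label{blocks}
Let $1<p\leq\infty$, and let $E=(\bigoplus_{k=1}^\infty G_k)_p$ with each $G_k$
finite-dimensional.  Let $T_1,\ldots,T_n$ be contractions on $E$, and let $0<\epsilon<1$.  Then
condition (\ref{tr:one}) of Proposition~\ref{transfer} can be met with a countable family
$(X_\gamma)$, each member of which is the $\ell^p$-sum of finitely many of the $G_k$.
\end{lemma}
\begin{proof}
Set $\eta=\epsilon/8$, and let $P_m$ be the projection onto the first $m$ summands.  Then
$P_m\rightarrow\id_E$ strongly and, as $p>1$, also $P_m'\rightarrow\id_{E'}$ strongly.  As each
$P_m$ has finite rank, we can choose $0=m_0<m_1<m_2<\cdots$ with
\[ \|(\id-P_{m_{j+1}})T_iP_{m_j}\|+\|P_{m_j}T_i(\id-P_{m_{j+1}})\|\leq2^{-j}\eta
\qquad (j\geq1,\ 1\leq i\leq n). \]
Let $Q_j=P_{m_j}-P_{m_{j-1}}$, and set
\[ T_i^0=T_i-\sum_{j=1}^\infty\big((\id-P_{m_{j+1}})T_iQ_j+Q_jT_i(\id-P_{m_{j+1}})\big). \]
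Then $\|T_i-T_i^0\|\leq\eta$.  The block $Q_kT_i^0Q_j$ equals $Q_kT_iQ_j$ when $|k-j|\leq1$, and
is zero otherwise.

For an integer $h\geq3$, define an $h$-periodic function on $\mathbb Z$ by
\[ \phi(j)=\min\big\{1,\ \eta\dist\big(j,h\mathbb Z\cup(1+h\mathbb Z)\big)\big\}. \]
The number of $j$ in a period with $\phi(j)\neq1$ is bounded independently of $h$.  We can hence
fix $h$ so that $c=h^{-1}\sum_{j=1}^h\phi(j)^2$ is at least $(1+\epsilon)^{-1}$.  For
$1\leq\rho\leq h$, let $\Phi_\rho=\sum_j\phi(j-\rho)Q_j$, the sum converging strongly.  Each
$\Phi_\rho$ is a contraction, and $\sum_\rho\Phi_\rho^2=hc\id_E$.

Let $\mc J_\rho$ be the partition of $\{1,2,\ldots\}$ into finite intervals which separates $j$
from $j+1$ exactly when $j\equiv\rho$ modulo $h$.  Write $Q_J=\sum_{j\in J}Q_j$, and let
\[ \mc D_\rho(T)=\sum_{J\in\mc J_\rho}Q_JTQ_J \qquad (T\in\mc B(E)), \]
so that $\|\mc D_\rho(T)\|\leq\|T\|$.  The non-zero blocks of $T_i^0-\mc D_\rho(T_i^0)$ lie in
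the positions $(j,j+1)$ and $(j+1,j)$ with $j\equiv\rho$.  As $\phi(0)=\phi(1)=0$, this
operator is annihilated on either side by $\Phi_\rho$.  Next,
$\Phi_\rho T_i^0-T_i^0\Phi_\rho$ is supported on the two diagonals $k-j=\pm1$, where its blocks
are $(\phi(k-\rho)-\phi(j-\rho))Q_kT_iQ_j$.  Each of these diagonals defines an operator of norm
at most $\eta$.  Allowing for the difference between $T_i$ and $T_i^0$, we conclude that
\[ \|\Phi_\rho T_i-\mc D_\rho(T_i)\Phi_\rho\|\leq4\eta, \qquad
\|T_i\Phi_\rho-\Phi_\rho\mc D_\rho(T_i)\|\leq4\eta. \]

Let $X=\ell^p_h(E)$ and $D_i=\bigoplus_\rho\mc D_\rho(T_i)$.  Thus $X$ is the $\ell^p$-sum of
the spaces $Q_J(E)$, indexed by the pairs $\gamma=(\rho,J)$ with $J\in\mc J_\rho$, and $D_i$ is
a direct sum of contractions on these spaces.  Define
\[ V(x)=h^{-1/p}\big(\Phi_\rho(x)\big)_{\rho=1}^h, \qquad
W\big((x_\rho)_{\rho=1}^h\big)=c^{-1}h^{-1/p'}\sum_{\rho=1}^h\Phi_\rho(x_\rho). \]
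Then $WV=\id_E$, while $\|V\|\leq1$ and $\|VT_i-D_iV\|\leq4\eta$.  By H\"older's inequality,
$\|W\|\leq c^{-1}\leq1+\epsilon$ and $\|T_iW-WD_i\|\leq4\eta c^{-1}\leq\epsilon$.
\end{proof}

\begin{definition}
A class $\mc C$ of finite-dimensional Banach spaces is \emph{$p$-admissible} if it contains
$\mathbb C$ and is closed under isometries, subspaces, finite $\ell^p$-sums, and finite
$\ell^q$-sums for at least one $q\in[1,\infty]\setminus\{2\}$.  A sequence $(G_k)$ of non-zero
members of $\mc C$ is \emph{dense} if, for each non-zero $F\in\mc C$ and each $\epsilon>0$,
infinitely many $G_k$ are $(1+\epsilon)$-isomorphic to $F$.
\end{definition}

Dense sequences always exist, because the Banach--Mazur compacta are separable metric spaces.
We come to our main result.

\begin{theorem}\label{main}
Let $1<p\leq\infty$, let $(G_k)$ be a dense sequence in a $p$-admissible class $\mc C$, and let
$E=(\bigoplus_kG_k)_p$.  Then $\mc B(E)$ is uniformly $1$-amenable.  Hence $\mc B(E)$, all the
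algebras $\ell^\infty(\mc B(E),I)$, and all ultrapowers of $\mc B(E)$, are $1$-amenable.
\end{theorem}
\begin{proof}
We apply Proposition~\ref{transfer}, with $q$ as in the definition of admissibility.
Lemma~\ref{blocks} gives condition (\ref{tr:one}), with a countable family $(X_\gamma)$ of
members of $\mc C$.  Each $Y(X_\gamma,D^\gamma)$ is isometric to a subspace of
$\ell^q_L(X_\gamma)$, and so belongs to $\mc C$.  We can hence choose distinct indices
$k(\gamma)$, and isomorphisms $A_\gamma:Y(X_\gamma,D^\gamma)\rightarrow G_{k(\gamma)}$, with
$\|A_\gamma\|\leq1$ and $\|A_\gamma^{-1}\|\leq1+\epsilon$.  Let $A=\bigoplus_\gamma A_\gamma$,
and let $B$ be the projection onto the summands $G_{k(\gamma)}$, followed by
$\bigoplus_\gamma A_\gamma^{-1}$.  This gives condition (\ref{tr:two}).  The last claim follows
from Theorem~\ref{ua_char}.
\end{proof}

\begin{corollary}\label{examples}
The algebra $\mc B(E)$ is uniformly $1$-amenable, and so amenable and ultra-amenable, when:
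\begin{enumerate}
\item\label{ex:one} $E=C_p$ for $1<p<\infty$, or $E$ is the corresponding $c_0$-sum;
\item\label{ex:two} $E$ is a suitable infinite-dimensional closed subspace of $\ell^p$, for any
given $p\in(1,\infty)$ with $p\neq2$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (\ref{ex:one}), let $\mc C$ be the class of all finite-dimensional spaces.  For
(\ref{ex:two}), let $\mc C$ consist of those which embed isometrically into $\ell^p$.  This
class is $p$-admissible, with $q=p$, and $E$ embeds isometrically into
$\ell^p(\ell^p)=\ell^p$.
\end{proof}

Of course, (\ref{ex:two}) is false for $p=2$.  Also, (\ref{ex:one}) is false for $p=1$.  Indeed,
$C_1$ has the metric approximation property, while $C_1'$ fails the approximation property by
\cite{WBJ2} and \cite{Enflo}, and this prevents $\mc B(C_1)$ from being amenable (see
\cite[Section~4]{Choi}).

Let $E$ be as in Theorem~\ref{main}, with $p<\infty$.  Then $E$ is separable and reflexive, and
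has an unconditional finite-dimensional decomposition.  It contains a complemented copy of
$\ell^p(E)$, so that $E\cong\ell^p(E)\cong E\oplus E$ by Pe{\l}czy\'nski's decomposition method.
The projections $P_m$ form a bounded approximate identity for $\mc K(E)$, and so $\mc K(E)$ is
ultra-amenable, as is the Calkin algebra of $E$.  Furthermore, $\mc B(E)=\mc K(E)''$ is an
amenable dual Banach algebra, and it has the non-amenable algebra $\mc B(\ell^p)$ as a corner.
By contrast, a von Neumann algebra which is amenable as a Banach algebra must be subhomogeneous.

It is claimed in \cite[Corollary~3.4]{DN} that $\mc B(E)$ is not amenable when $E$ is
infinite-dimensional, reflexive, has the approximation property, and is isomorphic to its
square.  This is deduced from \cite[Corollary~2.6]{DN}, which asserts that if $\mc A$ is Arens
regular and $\mc A''$ is amenable, then every closed subalgebra $\mf B$ of $\mc A''$ containing
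$\mc A$ as an ideal is amenable.  That assertion already fails for $\mc A=c_0$.  Let $(z_k)$ be a
dense sequence in the unit circle, let $A(\mathbb D)$ be the disc algebra, and set
\[ \mf B=c_0+\big\{(f(z_k))_k : f\in A(\mathbb D)\big\}\subseteq\ell^\infty. \]
As $\limsup_k|f(z_k)|=\|f\|_\infty$, we see that $\mf B$ is a closed subalgebra with
$\mf B/c_0\cong A(\mathbb D)$.  The disc algebra has a non-zero bounded point derivation, so
$\mf B$ is not amenable, although $\ell^\infty$ is.  The difficulty is in the last step of the
proof of \cite[Theorem~2.5]{DN}.  The proposed virtual diagonal has its product in the
weak$^*$-closure of $\mc A$ in $\mf B''$, and so this product cannot act as an identity on the
canonical image of $\mf B\setminus\mc A$.

\subsection{General Banach spaces}

If we allow uncountable sums, then we need no assumption of finite-dimensionality, and
operators become exactly block-diagonal.  In this subsection, we fix $p\in(1,\infty)$ with
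$p\neq2$, and we take $q=p$ in Section~\ref{renorm_sec}.

\begin{proposition}\label{large}
Let $\lambda$ be an infinite cardinal, and let $\mc C$ be a non-empty class of Banach spaces,
closed under isometries, such that:
\begin{enumerate}
\item $X'$ has density character at most $\lambda$, for each $X\in\mc C$;
\item the $\ell^p$-sum of at most $\lambda$ members of $\mc C$ is in $\mc C$;
\item all the spaces $Y(X,T)$ are in $\mc C$, for each $X\in\mc C$.
\end{enumerate}
Then there is an $\ell^p$-sum $E$ of members of $\mc C$, in which every member occurs up to
isometry, such that $\mc B(E)$ is uniformly $1$-amenable.
\end{proposition}
\begin{proof}
Each member of $\mc C$ has density character at most $\lambda$, so there is a set $\mc C_0$ of
representatives for the isometry classes in $\mc C$.  Let $\kappa\geq|\mc C_0|$ be an infinite
cardinal, and let $E=(\bigoplus_{\gamma\in\Gamma}E_\gamma)_p$, where each member of $\mc C_0$
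occurs $\kappa$ times.  Thus $|\Gamma|=\kappa$, and any $\ell^p$-sum of at most $\kappa$ members
of $\mc C$ is isometric to a $1$-complemented subspace of $E$.  Let $P_\gamma$ be the projection
onto $E_\gamma$.

Let $T_1,\ldots,T_n$ be contractions on $E$.  Form a graph on $\Gamma$ by joining $\gamma$ to
$\gamma'$ when $P_{\gamma'}T_iP_\gamma\neq0$ or $P_\gamma T_iP_{\gamma'}\neq0$ for some $i$.
Every vector in $E$, or in $E'=(\bigoplus_\gamma E_\gamma')_{p'}$, has countable support.  As
$T_i(E_\gamma)$ and $T_i'(E_\gamma')$ have density character at most $\lambda$, each vertex has
at most $\lambda$ neighbours.  So each connected component $\Lambda$ has at most $\lambda$
vertices, and $X_\Lambda=(\bigoplus_{\gamma\in\Lambda}E_\gamma)_p$ is in $\mc C$.

Now $E$ is the $\ell^p$-sum of the spaces $X_\Lambda$, each of which is invariant under every
$T_i$.  Thus condition (\ref{tr:one}) of Proposition~\ref{transfer} holds with $X=E$, $D_i=T_i$
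and $V=W=\id_E$.  The associated space $Y$ is an $\ell^p$-sum of at most $\kappa$ members of
$\mc C$, so condition (\ref{tr:two}) holds too.
\end{proof}

\begin{theorem}\label{every_space}
Every Banach space $X$ is isometric to a $1$-complemented subspace of a Banach space $E$ such
that $\mc B(E)$ is uniformly $1$-amenable.  We can take $E$ to be a closed subspace of an
$\ell^p$-sum of copies of $X$.  In particular, if $X$ is reflexive or super-reflexive, then so
is $E$.
\end{theorem}
\begin{proof}
Let $\lambda$ be an infinite cardinal which is at least the density character of $X'$, and let
$Z$ be the $\ell^p$-sum of $\lambda$ copies of $X$.  Let $\mc C$ be the class of spaces
isometric to a closed subspace of $Z$.  The dual of such a space is a quotient of $Z'$, and so
has density character at most $\lambda$.  The $\ell^p$-sum of $\lambda$ copies of $Z$ is
isometric to $Z$, and $Y(F,T)$ embeds isometrically into $\ell^p_L(F)$ for any $F$.  So
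Proposition~\ref{large} applies.
\end{proof}

Thus $\mc B(X)$ is always a corner of an amenable algebra of the form $\mc B(E)$.  By letting a
Banach algebra act on its unitisation, we see that every Banach algebra embeds isometrically
into such an algebra.

\subsection{Compact operators}

If the algebra of approximable operators on $E$ is amenable, then it has a bounded approximate
identity, and so $E$ has the bounded approximation property.  We now show that nothing of the
kind is true for $\mc K(E)$.

Recall that $E$ has the \emph{compact approximation property} when $\id_E$ is a limit of compact
operators, uniformly on compact sets.  If these can be chosen to be contractions, we add the
word \emph{metric}.  We use two known results.  Cho and Johnson show in \cite{CJ} that a
separable reflexive space with the compact approximation property has the metric compact
approximation property.  Willis constructs in \cite{Willis} a separable reflexive space with the
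compact approximation property which fails the approximation property.

\begin{theorem}
There is a separable reflexive Banach space $F$, failing the approximation property, such that
$\mc K(F)$ is ultra-amenable.
\end{theorem}
\begin{proof}
Fix $p=q\in(1,\infty)\setminus\{2\}$, and let $\mc C$ be the class of separable reflexive spaces
with the metric compact approximation property.  This class is closed under countable
$\ell^p$-sums.  By the result of Cho and Johnson it is closed under isomorphisms, and so it
contains $Y(X,T)$ whenever it contains $X$.  Let $E=(\bigoplus_{\gamma\in\Gamma}E_\gamma)_p$ be
given by Proposition~\ref{large}, with $\lambda=\aleph_0$.

There is a net of compact contractions on $E$ tending strongly to $\id_E$.  As $E$ is reflexive,
the adjoints tend to $\id_{E'}$ in the weak operator topology.  After taking convex combinations,
both nets converge strongly, and we then have a bounded approximate identity for $\mc K(E)$.
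Hence $\mc K(E)$ is ultra-amenable, and so uniformly $C$-amenable for some $C$.

It remains to pass to a separable space.  For $\Lambda\subseteq\Gamma$, let $P_\Lambda$ be the
projection onto $E_\Lambda=(\bigoplus_{\gamma\in\Lambda}E_\gamma)_p$, and identify
$\mc K(E_\Lambda)$ with $P_\Lambda\mc K(E)P_\Lambda$.  If $\Lambda$ is countable, then
$E_\Lambda$ is separable and reflexive, so $\mc K(E_\Lambda)$ is separable.  Every compact
operator on $E$ lies in such a subalgebra, as it and its adjoint have separable range.  Let
$\Lambda_0$ consist of one index at which Willis's space occurs.  Given a countable $\Lambda_m$,
choose a solution of (\ref{eq:unif}) over $\mc K(E)$ for each rational $\epsilon>0$ and each
finite tuple from a countable dense subset of the unit ball of $\mc K(E_{\Lambda_m})$.  Then
choose a countable $\Lambda_{m+1}\supseteq\Lambda_m$ so that all these tensors lie in
$\mc K(E_{\Lambda_{m+1}})\otimes\mc K(E_{\Lambda_{m+1}})$.

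Let $F=E_\Lambda$, where $\Lambda=\bigcup_m\Lambda_m$.  Compressing by $P_\Lambda$ shows that
the chosen tensors satisfy (\ref{eq:unif}) over $\mc K(F)$.  The union of the algebras
$\mc K(E_{\Lambda_m})$ is dense in $\mc K(F)$, which is therefore uniformly $C$-amenable.  As
Willis's space is complemented in $F$, the approximation property fails for $F$.
\end{proof}

\section{General Banach algebras}

The algebras given by Theorem~\ref{every_space} are very large.  We now work directly with a
Banach algebra, which allows us to preserve separability.  Throughout this section we take
$q=\infty$ in Section~\ref{renorm_sec}, and units have norm one.

\subsection{Corners}

\begin{lemma}\label{one_step}
Let $\mc A$ be a unital Banach algebra, let $a_1,\ldots,a_n$ be in its unit ball, and let
$0<\epsilon<1$.  There is a Banach algebra $\mf B$, separable if $\mc A$ is, an isometric
homomorphism $j:\mc A\rightarrow\mf B$ with $j(1)\mf Bj(1)=j(\mc A)$, and
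$\tau'\in\mf B\otimes\mf B$ with
\[ \Delta(\tau')=j(1), \qquad \|\tau'\|_{(N)}\leq1+\epsilon, \qquad
\|j(a_i)\cdot\tau'-\tau'\cdot j(a_i)\|_{(N)}\leq\epsilon \quad (1\leq i\leq n). \]
Here $N$ depends only upon $n$ and $\epsilon$.
\end{lemma}
\begin{proof}
Let $X=\mc A$.  Left multiplication identifies $\mc A$ isometrically with the algebra of right
$\mc A$-module maps on $X$.  Let $Y=Y(X,(a_1,\ldots,a_n))$, which is the right module
$\mc A^{2M}$ under an equivalent norm.  Let $\mf B$ be the closed subalgebra of $\mc B(Y)$
consisting of the right module maps.  It is isomorphic to the algebra of $2M\times2M$ matrices
over $\mc A$, and so is separable if $\mc A$ is.

All of the $R_{\alpha,k}$ and $S_{\alpha,k}$ are right module maps.  Let $R_0$ and $S_0$ be one
such pair with $\alpha\in\Omega_0$.  By Proposition~\ref{key}, these are contractions with
$R_0S_0=\id_X$.  Hence $j(a)=S_0aR_0$ defines an isometric homomorphism.  For $b\in\mf B$, the
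module map $R_0bS_0$ lies in $\mc A$, and $j(1)bj(1)=j(R_0bS_0)$.  Finally, let $\tau'$ be the
image of the tensor (\ref{eq:tau}) under the map $R\otimes S\mapsto S_0R\otimes SR_0$.  This map
turns the actions of $a\in\mc A$ into the actions of $j(a)$, and it sends each
$R_{\alpha,k}\otimes S_{\alpha,k}$ to an elementary tensor over $\mf B$.  So the required
properties follow from parts (\ref{key:one})--(\ref{key:four}) of Proposition~\ref{key}.
\end{proof}

\begin{theorem}\label{every_algebra}
Let $\mc A$ be a unital Banach algebra.  There is a uniformly $1$-amenable Banach algebra
$\mf B$, and an idempotent $e\in\mf B$ of norm one, such that $e\mf Be$ is isometrically
isomorphic to $\mc A$.  If $\mc A$ is separable, then $\mf B$ can be taken to be separable.
\end{theorem}
\begin{proof}
Let $e$ be the unit of $\mc A$.  Call a Banach algebra $\mf D$ an \emph{extension} if it contains
$\mc A$ isometrically, with $e\mf De=\mc A$.  The unitisation of an extension is an extension,
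and so is the algebra obtained by applying Lemma~\ref{one_step} to a unital extension.  As
$\mc A$ is complete, the completed union of a chain of extensions is again an extension.

Given an extension $\mf D$, fix a dense subset of its unit ball, countable if $\mf D$ is
separable.  Well-order the pairs consisting of a finite tuple from this set and a rational
$\epsilon\in(0,1)$.  For each pair in turn, we unitise and apply Lemma~\ref{one_step}, taking
completed unions at limit stages.  This produces an extension $\mf D^+\supseteq\mf D$, separable
if $\mf D$ is.  Over $\mf D^+$, we can solve (\ref{eq:unif}) for each of the pairs, with $C=1$,
and with $N$ depending only upon $n$ and $\epsilon$.

Let $\mf D_0=\mc A$ and $\mf D_{m+1}=\mf D_m^+$, and let $\mf B$ be the completion of
$\bigcup_m\mf D_m$.  Then $\mf B$ is an extension.  For each $n$, the $n$-tuples which we have
treated are dense among all $n$-tuples from the unit ball of $\mf B$, and so $\mf B$ is uniformly
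$1$-amenable.
\end{proof}

\subsection{Biduals}

A C$^*$-algebra is ultra-amenable if and only if its bidual is amenable.  After proving this,
Daws remarks in \cite[Section~5.2]{Daws} that he expects the equivalence to fail for general
Banach algebras, but has no counter-example.  We can now provide one.  Write $\Box$ and
$\Diamond$ for the first and second Arens products, so that $\Phi\mapsto\Phi\Box\Psi$ is
weak$^*$-continuous for each $\Psi$.

\begin{proposition}
There is a separable ultra-amenable Banach algebra whose bidual is not amenable for either
Arens product.
\end{proposition}
\begin{proof}
Write $C_1=(\bigoplus_kG_k)_1$, let $P_m$ be the projection onto the first $m$ summands, and let
$\mc A$ be the closure of $\bigcup_mP_m\mc B(C_1)P_m$.  Let $T_1,\ldots,T_n$ be contractions in
$P_m\mc B(C_1)P_m$, which we regard as operators on $X=P_m(C_1)$.  Then $Y(X,T)$ is
finite-dimensional, and so is $(1+\epsilon)$-isomorphic to some $G_k$.  Let $A$ and $B$ be the
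resulting maps into and out of $C_1$, let $V=P_m$, and let $W$ be the inclusion of $X$.  The map
(\ref{eq:push}) then takes values in $\mc A\otimes\mc A$, and intertwines the actions of the
$T_i$.  It carries the tensor of Proposition~\ref{key} to one whose product is $P_m$.  By
(\ref{eq:key}), it follows that $\mc A$ is uniformly $1$-amenable.

Choose unit vectors $x_k\in G_k$, and $\mu\in C_1'$ with $\ip{\mu}{x_k}=1$ for all $k$.  Define a
bounded sequence in $\mc A$ by $b_k(x)=\ip{\mu}{P_1(x)}x_k$, and let $\Psi\in\mc A''$ be a
weak$^*$-cluster point.  The functional $a\mapsto\ip{\mu}{a(x_1)}$ takes the value $1$ at each
$b_k$, so $\Psi\neq0$.  However, $ab_k\rightarrow0$ for each $a\in\mc A$.  Thus $a\cdot\Psi=0$,
and so $\Phi\Box\Psi=0$ for every $\Phi\in\mc A''$.  Hence $(\mc A'',\Box)$ has no left
approximate identity, and is not amenable.

Now $((\mc A^{\op})'',\Diamond)$ is the opposite algebra of $(\mc A'',\Box)$.  So
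$\mc A\oplus\mc A^{\op}$ is ultra-amenable, while its bidual has a non-amenable quotient for each
of the Arens products.
\end{proof}

We finish with two problems which these methods leave open.  Section~\ref{renorm_sec} applies
with $q=1$, but Lemma~\ref{blocks} requires $p>1$, and we do not know whether $\mc B(E)$ is
amenable for some infinite-dimensional subspace $E$ of $\ell^1$.  Also, the passage from
$\ell^q_L(X)$ to its subspace $Y(X,T)$ takes no account of any lattice structure on $X$.  We do
not know whether $\mc B(E)$ can be amenable for an infinite-dimensional space with an
unconditional basis.

\begin{thebibliography}{99}
\normalsize

\bibitem{AH} S.\,A. Argyros, R.\,G. Haydon, A hereditarily indecomposable
$\mc L_\infty$-space that solves the scalar-plus-compact problem,
\emph{Acta Math.} 206 (2011) 1--54.

\bibitem{Arveson} W. Arveson, Notes on extensions of C$^*$-algebras,
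\emph{Duke Math. J.} 44 (1977) 329--355.

\bibitem{BG} A. Blanco, N. Gr{\o}nb{\ae}k, Amenability of algebras of approximable operators,
\emph{Israel J. Math.} 171 (2009) 127--156; arXiv:0804.1725.

\bibitem{CJ} C.-M. Cho, W.\,B. Johnson, A characterization of subspaces $X$ of $\ell_p$ for
which $K(X)$ is an $M$-ideal in $L(X)$, \emph{Proc. Amer. Math. Soc.} 93 (1985) 466--470.

\bibitem{Choi} Y. Choi, A short proof that $\mc B(L_1)$ is not amenable,
\emph{Proc. Roy. Soc. Edinburgh Sect. A} 151 (2021) 1758--1767; arXiv:2009.04028.

\bibitem{Daws} M. Daws, Amenability of ultrapowers of Banach algebras,
\emph{Proc. Edinb. Math. Soc.} 52 (2009) 307--338; with erratum, arXiv:0708.4195.

\bibitem{DN} M. Daws, M. Neufang, (Non-)amenability of $\mc B(E)$ and Banach space geometry,
preprint, arXiv:2301.03562.

\bibitem{DR} M. Daws, V. Runde, Can $\mc B(\ell^p)$ ever be amenable?,
\emph{Studia Math.} 188 (2008) 151--174; arXiv:0711.4311.

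\bibitem{Enflo} P. Enflo, A counterexample to the approximation problem in Banach spaces,
\emph{Acta Math.} 130 (1973) 309--317.

\bibitem{GJW} N. Gr{\o}nb{\ae}k, B.\,E. Johnson, G.\,A. Willis, Amenability of Banach algebras
of compact operators, \emph{Israel J. Math.} 87 (1994) 289--324; arXiv:math/9209211.

\bibitem{BEJ} B.\,E. Johnson, Cohomology in Banach algebras,
\emph{Mem. Amer. Math. Soc.} 127 (1972).

\bibitem{WBJ1} W.\,B. Johnson, Factoring compact operators,
\emph{Israel J. Math.} 9 (1971) 337--345.

\bibitem{WBJ2} W.\,B. Johnson, A complementably universal conjugate Banach space and its
relation to the approximation problem, \emph{Israel J. Math.} 13 (1972) 301--310.

\bibitem{Ozawa} N. Ozawa, A note on non-amenability of $\mc B(\ell_p)$ for $p=1,2$,
\emph{Internat. J. Math.} 15 (2004) 557--565.

\bibitem{Pisier} G. Pisier, On Read's proof that $B(\ell_1)$ is not amenable, in
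\emph{Geometric aspects of functional analysis}, Lecture Notes in Math. 1850
(Springer, 2004) 269--275.

\bibitem{Read} C.\,J. Read, Relative amenability and the non-amenability of $B(l^1)$,
\emph{J. Aust. Math. Soc.} 80 (2006) 317--333.

\bibitem{RundeBook} V. Runde, \emph{Lectures on amenability},
Lecture Notes in Math. 1774 (Springer, 2002).

\bibitem{RundeLp} V. Runde, $\mc B(\ell^p)$ is never amenable,
\emph{J. Amer. Math. Soc.} 23 (2010) 1175--1185.

\bibitem{RundeSurvey} V. Runde, (Non-)amenability of $\mc B(E)$,
\emph{Banach Center Publ.} 91 (2010) 339--351; arXiv:0909.2628.

\bibitem{Sz} A. Szankowski, Subspaces without the approximation property,
\emph{Israel J. Math.} 30 (1978) 123--129.

\bibitem{Was} S. Wassermann, On tensor products of certain group C$^*$-algebras,
\emph{J. Funct. Anal.} 23 (1976) 239--254.

\bibitem{Willis} G.\,A. Willis, The compact approximation property does not imply the
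approximation property, \emph{Studia Math.} 103 (1992) 99--108.

\end{thebibliography}

\end{document}
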